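\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[british]{babel}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\om}{\omega}
\newcommand{\bom}{\boldsymbol{\omega}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Lm}{\Lambda}
\newcommand{\w}{\wedge}
\newcommand{\nn}[1]{\|#1\|_{*}}
\DeclareMathOperator{\dv}{div}

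\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\allowdisplaybreaks

\begin{document}
\title{$\SU(2)$-structures with small torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the closed $4$-manifolds on which the intrinsic torsion $T$ of an $\SU(2)$-structure can be made small. If $\diam(M)\sup|T|$ is less than an absolute constant, then $M$ is the K3 surface or a nilmanifold. On each of these manifolds the product can be made arbitrarily small. Nothing is assumed about curvature, volume or injectivity radius. The proof rests on a comparison theory which holds in all dimensions. For $\SU(m)$-, $\Sp(m)$-, $\rG_2$- and $\Spin(7)$-structures, a bound on the torsion alone implies Gaussian heat kernel estimates, relative volume comparison and a Margulis lemma. Together with a diameter bound, it implies Gromov--Hausdorff precompactness. In the K3 case we obtain the homeomorphism type and a nearby hypersymplectic triple. The smooth type then follows from a recent preprint resolving Donaldson's hypersymplectic conjecture.
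\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the geometry controlled by the intrinsic torsion $T$ of an $H$-structure, when $H$ is one of the Ricci-flat holonomy groups $\SU(m)$, $\Sp(m)$, $\rG_2$, $\Spin(7)$. Our main case is $H=\SU(2)$, on $4$-manifolds. A common strategy for finding torsion-free structures is to make $T$ small, by gluing or along a geometric flow. Fowdar and S\'a Earp \cite{FS} classified the second-order flows of $\SU(2)$-structures, proved short-time existence for many of them, and asked for a long-time theory; see also \cite{FFLMS} for general $H$. Any such theory meets two questions which do not depend on the flow. On which manifolds can the torsion become small? What compactness is available while it stays bounded?

The difficulty is that $T$ involves one derivative of the structure and the curvature involves two, so a bound on $T$ does not bound even the scalar curvature. It does, however, make the Ricci tensor the \emph{divergence} of a bounded tensor, up to a bounded error. We show that this is enough for comparison geometry, and we use it to answer the first question completely in dimension four.

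\subsection{Almost hyperK\"ahler \texorpdfstring{$4$}{4}-manifolds}

Let $\bom=(\om_1,\om_2,\om_3)$ be an $\SU(2)$-structure on a closed connected $4$-manifold $M$, with induced metric $g$. Its distance from being hyperK\"ahler is measured by the scale-invariant number
\[
\tau(\bom):=\diam(M,g)\,\sup_M|T|.
\]
The study of $\tau$ is related to several earlier lines of work:
\begin{itemize}
\item By the theorem of Gromov and Ruh \cite{Gro,Ruh}, almost flat manifolds are infranilmanifolds. Ghanaat \cite{Gha89} proved a first-order version: a manifold with a coframe of small torsion, relative to the diameter, is a nilmanifold. This settles our problem for the trivial structure group, whose torsion determines the whole curvature tensor. The torsion of an $\SU(2)$-structure does not determine the anti-self-dual Weyl curvature \cite[\S4]{FS}, and K3 surfaces show that this curvature can concentrate while $T=0$.

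\item Ammann and Sprouse \cite{AS} recognise nilmanifolds from almost parallel spinors under a two-sided bound on sectional curvature; see also \cite{ACGR}. Kapovitch and Lott \cite{KL} recognise the K3 surface among almost Ricci-flat spin $4$-manifolds under a non-collapsing hypothesis. Joyce's perturbation theorem \cite{Joy}, and the compactness theorems used for flows \cite{LW,Dut}, require bounds on curvature and injectivity radius. A compactness theory for $\rG_2$-solitons, based on Bakry--\'Emery comparison, is given in \cite{LMZ}.

\item The heat kernel estimates of Li and Yau \cite{LY} have been extended to Ricci lower bounds of Kato type \cite{Car,Ros}, and to lower bounds $\Ric\geq\kappa g$ with $\kappa$ a scalar distribution; see \cite{Stu,BRRT}. Our lower bound is tensor-valued. The least eigenvalue of a divergence is not itself a divergence, so these results do not apply directly.
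\end{itemize}

\subsection{Main results}

We list the results in order of importance.
\begin{itemize}
\item Theorem \ref{thm: gap} gives an absolute constant $\ep_0>0$ with the following property. \emph{If a closed connected $4$-manifold carries an $\SU(2)$-structure with $\tau(\bom)\leq\ep_0$, then it is diffeomorphic to the K3 surface or to a nilmanifold.} On each of these manifolds $\inf\tau=0$, so the list is exact. Arbitrary collapse and arbitrary concentration of curvature are allowed.

\item In Theorem \ref{thm: comparison} we prove two-sided Gaussian heat kernel bounds and relative volume comparison, with the Euclidean exponent, whenever $\Ric\geq\dv A-K^2g$ with $|A|\leq K$. By Proposition \ref{prop: spinor}, this covers all $\SU(m)$-, $\Sp(m)$-, $\rG_2$- and $\Spin(7)$-structures with bounded torsion.

\item Corollary \ref{cor: topology} shows that closed manifolds with such structures, of bounded torsion and diameter, form a Gromov--Hausdorff precompact class with bounded first Betti number. If $\diam\cdot\sup|T|$ is small, the fundamental group is virtually nilpotent. In dimension four, an upper bound on $\tau$ bounds all the Betti numbers.

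\item In \S\ref{sec: sharp} we show that $\sup|T|$ cannot be replaced in Theorem \ref{thm: gap} by an $L^q$-norm with $q<4$. In particular, it cannot be replaced by the Dirichlet energy.
\end{itemize}

One step relies on an unrefereed source. In the K3 case we prove that $M$ is homeomorphic to K3 and that $\bom$ is $C^0$-close to a hypersymplectic triple. To pass from there to the diffeomorphism type we quote the preprint \cite{OAI}, which is used nowhere else in the proofs.

\subsection{Notation and conventions}

Manifolds are connected and tensors are smooth. For a bundle-valued $1$-form $X$ we write $\dv X=\nabla^kX_k$, so that $\nabla^*\nabla=-\dv\nabla$. On functions, $\Delta=\dv\nabla$ and $\Box=\partial_t-\Delta$. The heat semigroup is $P_t$, with kernel $p_t(x,y)$. We write $|E|$ for the volume of a set, and $V(x,r)=|B(x,r)|$.

On a closed manifold, the norms $\|\cdot\|_q$ and the mean $\bar\vp$ of a function refer to the \emph{probability} measure $\mu=\vol/|M|$. The letters $C,c$ denote positive constants which may change from line to line. They depend only on the dimension, unless we say otherwise. A \emph{nilmanifold} is a compact quotient of a simply connected nilpotent Lie group by a lattice; this includes tori.

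\section{Background on \texorpdfstring{$\SU(2)$}{SU(2)}-structures}

\subsection{Torsion and curvature}

We follow \cite[\S2]{FS}. An $\SU(2)$-structure determines a metric $g$, an orientation and three anticommuting orthogonal almost complex structures $J_i$. The forms $\om_i=g(J_i\cdot,\cdot)$ are an orthogonal frame of $\Lm^2_+$, with $|\om_i|^2=2$. The intrinsic torsion is $T=\sum_i a_i\otimes\om_i$, where
\[
\nabla\om_i=a_k\otimes\om_j-a_j\otimes\om_k,\quad\text{for $(i,j,k)$ a cyclic permutation of $(1,2,3)$}.
\]
Thus $T$ is the connection form of $\Lm^2_+$ in this frame, and $|\nabla\om_i|+|\nabla J_i|\leq C|T|$.

The manifold is spin and $c_1(J_1)=0$. When it is closed, it follows that $2\chi+3\sigma=0$, where $\chi$ is the Euler characteristic and $\sigma$ the signature. By Rokhlin's theorem there is an integer $k$ such that
\begin{equation}\label{eq: numerics}
\sigma=-16k,\qquad \chi=24k,\qquad 1-b_1+b^+=\tfrac12(\chi+\sigma)=4k .
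\end{equation}

We call a bundle map \emph{natural} if it is induced by a fixed $\SO(4)$-equivariant linear map. Natural maps are parallel. If $\ell$ is natural and $\Gamma$ is a tensor, then
\begin{equation}\label{eq: natural}
\ell(\nabla\Gamma)=\dv\cA,\quad\text{where}\quad \cA_k:=\ell(e^k\otimes\Gamma).
\end{equation}

\begin{lemma}\label{lem: div form}
Let $E$ be $\Lm^2_+$ or $T^*M$, and let $\Gamma$ be its Levi-Civita connection form in a global orthonormal frame. Every natural linear image of the curvature of $E$ can be written as
\[
\dv\cA+\cB,\quad\text{with}\quad |\cA|\leq C|\Gamma|,\quad|\cB|\leq C|\Gamma|^2 .
\]
In particular, for an $\SU(2)$-structure, every natural linear image of $(\Scal,\Ric_0,W^+)$ has this form, with $|\cA|\leq C|T|$ and $|\cB|\leq C|T|^2$.
\end{lemma}
\begin{proof}
Regard $\Gamma$ as a section of $T^*M\otimes\mathfrak{so}(E)$. The curvature is $d\Gamma+\Gamma\w\Gamma=d_\nabla\Gamma-\Gamma\w\Gamma$, so \eqref{eq: natural} applies. The curvature of $\Lm^2_+$ consists of the blocks $W^++\Scal/12$ and $\Ric_0$ of the curvature operator.
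\end{proof}

Explicit formulae for these curvature components are given in \cite[\S4.3]{FS}. In higher dimensions we shall only need the Ricci tensor.

\begin{definition}
Let $K>0$. A Riemannian manifold satisfies \emph{condition $(R_K)$} if there is a section $A$ of $T^*M\otimes S^2T^*M$ such that
\[
|A|\leq K\quad\text{and}\quad \Ric_{ij}\geq\nabla^kA_{kij}-K^2g_{ij}.
\]
\end{definition}

Note that $(R_K)$ implies $(R_{K'})$ for $K'\geq K$, and that $K$ scales as an inverse length.

\begin{proposition}\label{prop: spinor}
Suppose that $M^n$ carries a unit spinor with $|\nabla\psi|\leq K$, or an $H$-structure with $|T|\leq K$, where $H$ is $\SU(m)$, $\Sp(m)$, $\rG_2$ or $\Spin(7)$. Then $M$ satisfies $(R_{CK})$.
\end{proposition}
\begin{proof}
Each of these groups lifts to $\Spin(n)$ and fixes a spinor \cite{Wan}. An $H$-structure therefore gives a unit spinor $\psi$ which is parallel for the canonical $H$-connection, so $|\nabla\psi|\leq C|T|$.

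For any spinor one has \cite[\S3.1]{Fri}
\[
\sum_k e_k\cdot\big(\nabla^2_{e_k,X}\psi-\nabla^2_{X,e_k}\psi\big)=\tfrac12\Ric(X)\cdot\psi .
\]
Take the real inner product with $Y\cdot\psi$ and use $|\psi|=1$. This gives $\Ric=\mathcal P(\nabla^2\psi,\psi)$, for a universal parallel bilinear map $\mathcal P$ with values in symmetric $2$-tensors. Put $A_k=\mathcal P(e^k\otimes\nabla\psi,\psi)$. Then $|A|\leq C|\nabla\psi|$ and $|\Ric-\dv A|\leq C|\nabla\psi|^2$.
\end{proof}

\subsection{Results from the literature}

Besides classical results, we use the following four theorems.

\begin{theorem}[Ghanaat \cite{Gha89}; see also \cite{Gha91}]\label{thm: Ghanaat}
There is $\ep(n)>0$ with the following property. Let $\theta$ be a coframe on a closed $n$-manifold $M$, and give $M$ the metric in which $\theta$ is orthonormal. If $\diam(M)\sup|d\theta|<\ep(n)$, then $M$ is diffeomorphic to a nilmanifold.
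\end{theorem}

\begin{theorem}[Breuillard--Green--Tao \cite{BGT}]\label{thm: BGT}
For every $N$ there is $\ep(N)>0$ with the following property. Let $X$ be a metric space in which each ball of radius $4$ is covered by $N$ balls of radius $1$, and let a group of isometries act discretely on $X$. For each $x\in X$, the elements moving $x$ by less than $\ep(N)$ generate a virtually nilpotent group.
\end{theorem}

\begin{theorem}[Bauer {\cite[Corollary 1.2]{Bau}}]\label{thm: Bauer}
A closed symplectic $4$-manifold with torsion first Chern class has $b^+\leq3$.
\end{theorem}

A triple of closed $2$-forms is \emph{hypersymplectic} if the matrix $(\eta_i\w\eta_j)$ is positive definite at every point. The next statement answers a question of Donaldson \cite{Don}.

\begin{theorem}[OpenAI {\cite[Theorem 1.1 and its corollaries]{OAI}}]\label{thm: OAI}
A closed $4$-manifold with a hypersymplectic triple admits a hyperK\"ahler structure. It is therefore diffeomorphic to the K3 surface or to $T^4$.
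\end{theorem}

\section{Comparison geometry under a torsion bound}\label{sec: comparison}

In this section $(M^n,g)$, $n\geq2$, is a closed manifold satisfying $(R_K)$, or a Riemannian covering of one. Our goal is the following result.

\begin{theorem}\label{thm: comparison}
There are constants $c,C>0$, depending only on $n$, such that the following hold with $\rho=c/K$.
\begin{enumerate}
\item For $0<t\leq\rho^2$ and $x,y\in M$,
\[
\frac{e^{-Cd(x,y)^2/t}}{C\,V(x,\sqrt t)}\leq p_t(x,y)\leq\frac{C\,e^{-d(x,y)^2/Ct}}{V(x,\sqrt t)} .
\]
\item For $0<r\leq R\leq\rho$ and $x\in M$, we have $V(x,R)\leq C(R/r)^nV(x,r)$.
\item If $n\geq3$ and $M$ is closed, with diameter $D\leq\rho$, then every function $\vp$ satisfies
\[
\|\vp-\bar\vp\|_{2n/(n-2)}\leq CD\|\nabla\vp\|_2 .
\]
\end{enumerate}
\end{theorem}

By \cite[Chapter 5]{SC}, the first assertion also yields the local Poincar\'e inequality and the parabolic Harnack inequality at scales below $\rho$.

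The usual proofs use Jacobi fields or the maximum principle, and both see the Ricci tensor pointwise. We integrate by parts against the heat kernel instead. This moves the derivative from $A$ onto the kernel, so we first need to bound the gradient of the kernel in an integral sense. The use of Fisher information and entropy for this purpose is modelled on the work of Ni \cite{Ni} and Bamler \cite{Bam}.

Since $M$ has bounded geometry, the following qualitative facts are available \cite{CLY,LY}. The kernel has total mass $1$. For $t$ in a compact subset of $(0,\infty)$, the function $p_t(x,\cdot)$ and all its derivatives have Gaussian decay. The product $p_t(x,y)V(x,\sqrt t)$ is bounded for bounded $t$. If $\vp\in C_c^\infty(M)$, the derivatives of $P_t\vp$ are bounded for bounded $t$. These facts justify the integrations by parts below, and their constants never enter our estimates. We write $\nu_{x,t}$ for the probability measure $p_t(x,\cdot)\vol$.

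\subsection{Fisher information}

\begin{lemma}\label{lem: Fisher}
For $x\in M$ and $0<t\leq K^{-2}$,
\[
I(t):=\int_M\frac{|\nabla p_t(x,\cdot)|^2}{p_t(x,\cdot)}\,\vol\leq\frac n{2t}\big(1+CK\sqrt t\big).
\]
\end{lemma}
\begin{proof}
Write $p=p_t(x,\cdot)$ and fix $\delta>0$. Set $u=p+\delta$, $f=\log u$ and
\[
I_\delta=\int|\nabla f|^2u,\qquad Q=\int|\nabla^2f|^2u,\qquad U=\int|\nabla f|^4u .
\]
Two inequalities hold without any hypothesis on curvature. First,
\[
I_\delta=\int\langle\nabla f,\nabla p\rangle=-\int p\,\Delta f\leq\Big(\int p\,(\Delta f)^2\Big)^{1/2}\leq(nQ)^{1/2}.
\]
Second,
\[
U=\int|\nabla f|^2\langle\nabla f,\nabla u\rangle=-\int\big(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f)\big)u\leq(\sqrt n+2)(UQ)^{1/2},
\]
so that $U\leq CQ$.

Bochner's formula gives $\Box(u|\nabla f|^2)=-2u\big(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\big)$. By $(R_K)$ and integration by parts,
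\begin{align*}
-\int\Ric(\nabla f,\nabla f)u&\leq\int A_{kij}\big(2f_{ki}f_j+f_if_jf_k\big)u+K^2I_\delta\\
&\leq2K(QI_\delta)^{1/2}+K(UI_\delta)^{1/2}+K^2I_\delta\leq CK(QI_\delta)^{1/2}+K^2I_\delta .
\end{align*}
Using Young's inequality and $K\sqrt t\leq1$, we obtain a constant $C_1$ such that
\[
I_\delta'\leq-(2-K\sqrt t)Q+\frac{C_1K}{\sqrt t}I_\delta\leq-\frac{2-K\sqrt t}{n}I_\delta^2+\frac{C_1K}{\sqrt t}I_\delta .
\]
We may assume that $I_\delta>0$ up to the time considered, because a constant solution stays constant. Then
\[
\frac{d}{dt}\Big(\frac{e^{2C_1K\sqrt t}}{I_\delta}\Big)\geq\frac{2-K\sqrt t}{n},
\quad\text{and so}\quad
\frac{e^{2C_1K\sqrt t}}{I_\delta}\geq\frac{2t}{n}\Big(1-\frac{K\sqrt t}{3}\Big).
\]
Let $\delta\to0$ and apply monotone convergence.
\end{proof}

By Cauchy--Schwarz, $\int|\nabla p_t(x,\cdot)|\leq Ct^{-1/2}$. For $t\leq K^{-2}$ it follows that
\begin{equation}\label{eq: div smoothing}
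\|P_t\dv Z\|_\infty\leq Ct^{-1/2}\|Z\|_\infty .
\end{equation}
If $\vp$ is bounded and $1$-Lipschitz, then $|\partial_tP_t\vp(x)|=|\int\langle\nabla\vp,\nabla p_t(x,\cdot)\rangle|\leq Ct^{-1/2}$. Hence
\begin{equation}\label{eq: first moment}
|P_t\vp-\vp|\leq C\sqrt t .
\end{equation}

\subsection{Gradient estimates}

Let $\alpha$ be a $1$-form, and put $Z_k=A_{kij}\alpha^i\alpha^j$. Then $(\dv A)(\alpha,\alpha)\geq\dv Z-2K|\alpha||\nabla\alpha|$, so $(R_K)$ gives
\begin{equation}\label{eq: Bochner}
|\nabla\alpha|^2+\Ric(\alpha,\alpha)\geq\dv Z-2K^2|\alpha|^2,\quad\text{with}\quad|Z|\leq K|\alpha|^2 .
\end{equation}

\begin{lemma}\label{lem: gradient}
There is $\rho_0=c/K$ such that, for $0<t\leq\rho_0^2$, bounded $\vp$ and $R\geq0$,
\begin{gather}
\|\nabla P_t\vp\|^2_\infty\leq2\|\nabla\vp\|^2_\infty,\qquad\|\nabla P_t\vp\|_\infty\leq t^{-1/2}\|\vp\|_\infty,\label{eq: gradient}\\
\nu_{x,t}\big(M\setminus B(x,R)\big)\leq Ce^{-R^2/10t}.\label{eq: tail}
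\end{gather}
\end{lemma}
\begin{proof}
By approximation, it suffices to prove \eqref{eq: gradient} for $\vp\in C_c^\infty(M)$. Let $v=P_s\vp$ and $w=|\nabla v|^2$. Bochner's formula and \eqref{eq: Bochner} give
\[
\Box w\leq-2\dv Z+4K^2w,\quad\text{with}\quad|Z|\leq Kw .
\]
Duhamel's formula and \eqref{eq: div smoothing} then give
\[
\sup_{s\leq t}\|w(s)\|_\infty\leq\|\nabla\vp\|_\infty^2+CK\sqrt t\,\sup_{s\leq t}\|w(s)\|_\infty .
\]
Since $\Box(sw+\frac12v^2)=s\Box w$, they also give
\[
\sup_{s\leq t}s\|w(s)\|_\infty\leq\tfrac12\|\vp\|_\infty^2+CK\sqrt t\,\sup_{s\leq t}s\|w(s)\|_\infty .
\]
Choosing $\rho_0\leq1/K$ with $CK\rho_0\leq\frac12$ proves \eqref{eq: gradient}.

For \eqref{eq: tail} we use a standard concentration argument. Let $\vp=\min(d(x,\cdot),R)$ and $\lambda\geq0$. Since $|\nabla P_s\vp|^2\leq2$, the bounded function $\exp(\lambda P_s\vp+2\lambda^2s)$ is a supersolution of the heat equation. Together with \eqref{eq: first moment}, this yields
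\[
e^{\lambda R}\,\nu_{x,t}\big(M\setminus B(x,R)\big)\leq P_t(e^{\lambda\vp})(x)\leq\exp\big(C\lambda\sqrt t+2\lambda^2t\big).
\]
Now take $\lambda=R/4t$.
\end{proof}

By \eqref{eq: tail}, we can fix $a=a(n)\geq1$ such that
\begin{equation}\label{eq: nine tenths}
\nu_{x,t}\big(B(x,a\sqrt t)\big)\geq\tfrac9{10},\quad\text{for}\quad t\leq\rho_0^2 .
\end{equation}

\subsection{Volume growth and Gaussian bounds}

The idea of the next lemma is as follows. The Fisher information limits the rate at which the heat kernel can thin out, while the gradient estimate forces it to fill a ball of radius comparable to $\sqrt t$.

\begin{lemma}\label{lem: doubling}
For $r\leq\rho_0/8$ we have $V(x,2r)\leq CV(x,r)$.
\end{lemma}
\begin{proof}
Put $t_1=(r/a)^2$, $t_2=(8r)^2$ and $\lambda=1/(10V(x,r))$. For $L\geq1$, choose a smooth function $\zeta:\R\to[0,1]$ which vanishes on $(-\infty,-L]$, equals $1$ on $[0,\infty)$ and satisfies $|\zeta'|+|\zeta''|\leq C/L$. Define
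\[
F(p)=p\,\zeta\big(\log(p/\lambda)\big)\quad\text{and}\quad m(t)=\int F\big(p_t(x,\cdot)\big).
\]
The part of $B(x,r)$ where $p_{t_1}(x,\cdot)<\lambda$ has $\nu_{x,t_1}$-measure at most $\frac1{10}$. So $m(t_1)\geq\frac45$, by \eqref{eq: nine tenths}.

Since $|F''(p)|\leq C/(Lp)$, Lemma \ref{lem: Fisher} gives
\[
|m'(t)|=\Big|\int F''(p)|\nabla p|^2\Big|\leq\frac{C}{Lt}.
\]
The ratio $t_2/t_1$ depends only on $n$, so we can fix $L=L(n)$ such that $m(t_2)\geq\frac34$. The set $E=\{p_{t_2}(x,\cdot)>\lambda e^{-L}\}$ then satisfies
\[
P_{t_2}1_E(x)\geq\tfrac34\quad\text{and}\quad|E|\leq10e^LV(x,r).
\]
By \eqref{eq: gradient}, $P_{t_2}1_E\geq\frac12$ on $B(x,2r)$. Therefore $\frac12V(x,2r)\leq\int P_{t_2}1_E=|E|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: comparison}]
Set $\rho=\rho_0/8a$, let $t\leq\rho^2$, and write $d=d(x,y)$. Apply Lemma \ref{lem: doubling} along a chain of balls joining $x$ to $y$, and then at $y$. We obtain $N=N(n)\geq1$ such that
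\begin{equation}\label{eq: shifted}
V(x,\sqrt t)\leq C\delta^{-N}e^{Cd/\sqrt t}\,V(y,\delta\sqrt t),\quad\text{for}\quad0<\delta\leq1 .
\end{equation}

\emph{Upper bound.} Let $\Theta<\infty$ be the supremum of $p_t(x,y)V(x,\sqrt t)$ over $x,y\in M$ and $t\leq\rho^2$. Since $p_t(x,\cdot)=P_{t/2}\,p_{t/2}(x,\cdot)$, the estimate \eqref{eq: gradient} and doubling give
\begin{equation}\label{eq: kernel gradient}
\|\nabla p_t(x,\cdot)\|_\infty\leq\frac{C\Theta}{\sqrt t\,V(x,\sqrt t)} .
\end{equation}
Compare $p_t(x,y)$ with its average over $B(y,\delta\sqrt t)$, and bound that average by \eqref{eq: tail} and \eqref{eq: shifted}. The result is
\[
p_t(x,y)V(x,\sqrt t)\leq C\delta^{-N}e^{-d^2/20t}+C\delta\Theta .
\]
A small fixed $\delta$ shows that $\Theta\leq C$. The choice $\delta=e^{-d^2/40Nt}$ then gives the Gaussian upper bound.

\emph{Lower bound.} By \eqref{eq: nine tenths}, Cauchy--Schwarz and doubling,
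\[
p_t(x,x)=\int p_{t/2}(x,\cdot)^2\geq\frac{c}{V(x,a\sqrt t)}\geq\frac c{V(x,\sqrt t)} .
\]
By \eqref{eq: kernel gradient}, there is $c_1>0$ such that $p_t(x,y)\geq c/V(x,\sqrt t)$ whenever $d\leq c_1\sqrt t$.

For general $y$, let $j$ be the least positive integer with $j\geq9d^2/c_1^2t$, and put $s=t/j$. Divide a minimising geodesic from $x$ to $y$ into $j$ equal parts. In the semigroup formula $p_t=p_s*\dots*p_s$, restrict the integrals to the balls of radius $c_1\sqrt s/3$ about the division points. The previous bound and doubling give $p_t(x,y)\geq c^j/V(x,\sqrt t)$. This proves 1.

\emph{Volume comparison.} By 1., we have $|\log p_t(x,y)+\log V(x,\sqrt t)|\leq C(1+d^2/t)$. Integrating against $\nu_{x,t}$ and using \eqref{eq: tail}, we see that the entropy $\mathcal H(t)=-\int p_t(x,\cdot)\log p_t(x,\cdot)$ satisfies
\[
|\mathcal H(t)-\log V(x,\sqrt t)|\leq C .
\]
Since $\mathcal H'=I$, Lemma \ref{lem: Fisher} gives $\mathcal H(R^2)-\mathcal H(r^2)\leq n\log(R/r)+CKR$. This proves 2.

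\emph{Sobolev inequality.} By 1.\ and 2., the heat kernel relative to $\mu$ satisfies $|M|\,p_t\leq C(D^2/t)^{n/2}$ for $t\leq D^2$. Varopoulos' theorem \cite[\S2.4]{Dav} converts this into
\[
\|\vp\|_{2n/(n-2)}^2\leq C\big(D^2\|\nabla\vp\|_2^2+\|\vp\|_2^2\big).
\]
Moreover $|M|\,p_{D^2}\geq c$, by 1. So $P_{D^2}$ contracts the supremum norm of functions of mean zero by the factor $1-c$, and the first non-zero eigenvalue of $-\Delta$ is at least $c/D^2$. Applying both facts to $\vp-\bar\vp$ proves 3.
\end{proof}

\subsection{Compactness and topology}

\begin{corollary}\label{cor: topology}
Consider closed manifolds $M^n$ which satisfy $(R_K)$ and have diameter at most $D$.
\begin{enumerate}
\item For fixed $n,K,D$, they form a precompact class in the Gromov--Hausdorff topology.
\item Their first Betti numbers are at most $C(n,KD)$.
\item If $KD\leq\ep(n)$, then $b_1(M)\leq n$ and $\pi_1(M)$ is virtually nilpotent.
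\item If a closed $4$-manifold has an $\SU(2)$-structure with $\tau(\bom)\leq\Lambda$, then all its Betti numbers are at most $C(\Lambda)$. In particular, the simply connected ones fall into finitely many homeomorphism types.
\end{enumerate}
\end{corollary}
\begin{proof}
Integrating the lower bound for $p_{\rho^2}(x,\cdot)$ over $M$ gives $V(x,\rho)\geq c(n,KD)|M|$. Hence
\begin{equation}\label{eq: volume fraction}
V(x,r)\geq c(n,KD)(r/\rho)^n|M|,\quad\text{for}\quad r\leq\rho .
\end{equation}
This bounds the number of disjoint $r$-balls in $M$, and 1.\ follows from Gromov's criterion.

For the Betti numbers we adapt the argument of Li and Gallot \cite{Li,Gal}. Suppose that every element of a space of sections of a rank $l$ bundle satisfies $\|s\|_\infty^2\leq N\|s\|_2^2$. Then an orthonormal set in this space satisfies $\sum_i|s_i|^2\leq lN$ pointwise, so the space has dimension at most $lN$.

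Let $\alpha$ be a harmonic $1$-form and $v=|\alpha|^2$. By \eqref{eq: Bochner}, $\Delta v\geq2\dv Z-4K^2v$. So \eqref{eq: div smoothing} gives, for $t\leq\rho^2$,
\begin{equation}\label{eq: harmonic sup}
v=P_tv-\int_0^tP_s\Delta v\,ds\leq P_tv+CK\sqrt t\,\|v\|_\infty .
\end{equation}
Choose $t=c/K^2$ so that $CK\sqrt t\leq\frac12$. The upper Gaussian bound and \eqref{eq: volume fraction} give $\|v\|_\infty\leq C(n,KD)\bar v$, which proves 2.

If $KD$ is small, choose $t=D/K$ instead. By \eqref{eq: gradient}, $|P_tv-\bar v|\leq\sqrt{KD}\,\|v\|_\infty$. Then \eqref{eq: harmonic sup} gives $(1-C\sqrt{KD})\|v\|_\infty\leq\bar v$, so $b_1<n+1$.

Next, apply Theorem \ref{thm: comparison} to the universal cover, rescaled so that $\rho=10$. Each ball of radius $4$ is covered by $C(n)$ unit balls. The group $\pi_1(M)$ is generated by elements which move a base point by at most $3\,\diam(M)$, and in this scale $\diam(M)\leq CKD$. So Theorem \ref{thm: BGT} completes the proof of 3.

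For 4., the Hodge Laplacian on $\Lm^2_+$ is $\nabla^*\nabla-2W^++\Scal/3$. By Lemma \ref{lem: div form}, the squared norm $v$ of a harmonic self-dual form satisfies $\Delta v\geq\dv Z-CK^2v$, with $|Z|\leq CKv$, whenever $|T|\leq K$. The proof of 2.\ therefore bounds $b^+$ as well as $b_1$. By \eqref{eq: numerics}, $b^-=4-4b_1+5b^+$ is also bounded. There are finitely many unimodular forms of each rank, so the last claim follows from Freedman's theorem \cite{Fre}.
\end{proof}

\section{Linear estimates in dimension four}\label{sec: linear}

In this section $(M,g)$ is any closed Riemannian $4$-manifold such that
\begin{equation}\label{eq: Sobolev}
\|\vp-\bar\vp\|_4\leq S\|\nabla\vp\|_2,\quad\text{for all functions }\vp .
\end{equation}
Constants may depend on $S$, and integrals are taken with respect to $\mu$. Note that \eqref{eq: Sobolev} implies $\|\vp\|_4^2\leq C\int(|\nabla\vp|^2+\vp^2)$.

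Let $\cG=(1-\Delta)^{-1}$, acting on functions. This operator preserves positivity and mean values. For sections $\beta$ and $s$ of Euclidean bundles with metric connections, we define the norms
\[
[\beta]:=\big\|\cG|\beta|^2\big\|_\infty^{1/2}\quad\text{and}\quad\nn{s}:=\|s\|_\infty+[\nabla s].
\]
Norms of this kind were used by Taubes \cite{Tau92}. They suit our purpose because they do not involve the injectivity radius.

\begin{lemma}\label{lem: resolvent}
The following inequalities hold.
\begin{enumerate}
\item $\|\cG(\dv Z+W)\|_\infty\leq C(\|Z\|_8+\|W\|_4)$, for vector fields $Z$ and functions $W$.
\item $\|\beta\|_2\leq[\beta]\leq C\|\beta\|_8$ and $\cG(|\beta||\beta'|)\leq[\beta][\beta']$.
\item $\int|\beta|^2w^2\leq[\beta]^2\int(|\nabla w|^2+w^2)$, for all functions $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1., let $v=\cG(\dv Z+W)$ and $N=\|Z\|_8+\|W\|_4$, and put $m(k)=\mu\{v>k\}\leq1$ for $k\geq0$. Testing the equation against $(v-k)_+$ and using H\"older's inequality gives $\|(v-k)_+\|_4\leq CNm(k)^{3/8}$. Hence
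\[
m(h)\leq\Big(\frac{CN}{h-k}\Big)^4m(k)^{3/2},\quad\text{for}\quad h>k .
\]
The De Giorgi--Stampacchia iteration gives $v\leq CN$, and the same argument applies to $-v$.

Assertion 2.\ follows from 1., the preservation of means, and the Cauchy--Schwarz inequality for the positive kernel of $\cG$.

For 3., assume $\beta\not\equiv0$ and put $h=\cG|\beta|^2>0$. Then
\[
\int\frac{|\beta|^2w^2}{h}=\int\frac{w^2}{h}(1-\Delta)h=\int\Big(w^2+2\frac wh\langle\nabla w,\nabla h\rangle-\frac{w^2}{h^2}|\nabla h|^2\Big)\leq\int\big(w^2+|\nabla w|^2\big),
\]
and $h\leq[\beta]^2$.
\end{proof}

\begin{definition}
An operator $L$ on a Euclidean bundle $E$ with a metric connection is \emph{$\ep$-controlled} if
\[
L=\nabla^*\nabla+(\dv\cA)+\cB,\quad\text{with}\quad\|\cA\|_8\leq\ep,\quad\|\cB\|_4\leq\ep^2 .
\]
Here $\cA$ is an $\End(E)$-valued $1$-form, and $\dv\cA$ and $\cB$ act as endomorphisms.
\end{definition}

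No bound on the curvature of $E$ is required. We shall repeatedly use the identity
\begin{equation}\label{eq: Leibniz}
(\dv\cA)s=\dv(\cA s)-\cA^k\nabla_ks .
\end{equation}

\begin{proposition}\label{prop: linear}
There is $\ep_1=\ep_1(S)>0$ such that, if $L$ is $\ep$-controlled with $\ep\leq\ep_1$, then $L+1$ is invertible and the following hold.
\begin{enumerate}
\item If $(L+1)s=\dv X+Y$, then $\nn s\leq C\big(\|X\|_8+\big\|\cG|Y|\big\|_\infty\big)$.
\item If $Ls=\dv X+Y$, then $\nn s\leq C\big(\|X\|_8+\big\|\cG|Y|\big\|_\infty+\|s\|_2\big)$.
\item If $Ls=0$, then $\nn s\leq C\|s\|_2$ and $\|\nabla s\|_2\leq C\ep\|s\|_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that $L=\nabla^*\nabla$. The equation in 1.\ gives
\[
(1-\Delta)|s|^2+2|\nabla s|^2+|s|^2=2\dv\langle X,s\rangle-2\langle X,\nabla s\rangle+2\langle Y,s\rangle .
\]
Apply $\cG$ and use Lemma \ref{lem: resolvent}. At every point,
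\[
|s|^2+2\,\cG|\nabla s|^2\leq C\big(\|X\|_8+\big\|\cG|Y|\big\|_\infty\big)\nn s .
\]
This proves 1.\ in this case.

For general $L$, move the potential to the right-hand side using \eqref{eq: Leibniz}. The new terms satisfy
\[
\|\cA s\|_8+\big\|\cG\big(|\cA||\nabla s|+|\cB||s|\big)\big\|_\infty\leq C\ep\nn s,
\]
so they can be absorbed. In particular $L+1$ is injective. It is elliptic of index zero, hence invertible.

For 2., replace $Y$ by $Y+s$ in 1. The extra term is absorbed by means of
\[
\big\|\cG|s|\big\|_\infty\leq C\|s\|_4\leq C\|s\|_2^{1/2}\|s\|_\infty^{1/2}.
\]
The first estimate in 3.\ is a special case of 2. The second follows from it, because $\int\langle Ls,s\rangle=0$ gives
\[
\|\nabla s\|_2^2\leq2\ep\|s\|_\infty\|\nabla s\|_2+\ep^2\|s\|_\infty^2 .\qedhere
\]
\end{proof}

\section{Classification of almost hyperK\"ahler \texorpdfstring{$4$}{4}-manifolds}\label{sec: gap}

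We can now state the main theorem in full.

\begin{theorem}\label{thm: gap}
There are absolute constants $\ep_0,C>0$ with the following property. Let $\bom$ be an $\SU(2)$-structure on a closed connected $4$-manifold $M$, with $\tau(\bom)\leq\ep$ for some $0<\ep\leq\ep_0$.
\begin{enumerate}
\item If $b_1(M)=0$, then $M$ is homeomorphic to the K3 surface, and it carries a hypersymplectic triple with $\sup|\eta_i-\om_i|\leq C\ep$. By Theorem \ref{thm: OAI}, it is diffeomorphic to the K3 surface.
\item If $b_1(M)>0$, then $M$ is diffeomorphic to a nilmanifold.
\end{enumerate}
Conversely, the K3 surface and every $4$-dimensional nilmanifold carry $\SU(2)$-structures with $\tau$ arbitrarily small.
\end{theorem}

We first dispose of the converse. The K3 surface has hyperK\"ahler structures, by Yau's theorem. A nilmanifold has a coframe $e^1,\dots,e^4$ with $de^l=\sum_{i<j<l}c^l_{ij}\,e^i\w e^j$, for constants $c^l_{ij}$. Put $\theta^l=\delta^{3^l}e^l$. As $\delta\to0$, the structure constants of $\theta$ tend to zero and the diameter stays bounded. So the standard triple in the coframe $\theta$ has $\tau\to0$.

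The harder half of the theorem is the second case. A harmonic $1$-form $\alpha$ is almost parallel in $L^2$, so $(\alpha,J_1\alpha,J_2\alpha,J_3\alpha)$ is a natural candidate for Theorem \ref{thm: Ghanaat}. However, $\alpha$ could vanish where $W^-$ concentrates, as happens to the differential of the moment map at the centre of Taub--NUT space. One would like to exclude this by the Chern--Gauss--Bonnet formula, but that formula contains $\|\Ric\|_2$, which we do not control. We get around this in \S\ref{sec: Taubes} by changing the connection on $\Lm^2_-$.

For the rest of the section, rescale so that $\diam(M)=1$ and $|T|\leq\ep$. We decrease $\ep_0$ finitely many times without further comment. By Proposition \ref{prop: spinor} and Theorem \ref{thm: comparison}, the inequality \eqref{eq: Sobolev} holds with an absolute constant $S$. Hence all constants in \S\ref{sec: linear} are absolute.

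Let $L$ denote the Hodge Laplacian. On $\Lm^1$ and on $\Lm^2_+$, its Weitzenb\"ock term involves only $\Ric$ and $W^+$. By Lemma \ref{lem: div form}, $L$ is $C\ep$-controlled on both bundles, with the pointwise bounds $|\cA|\leq C\ep$ and $|\cB|\leq C\ep^2$.

\subsection{Self-dual harmonic forms and the K3 case}

\begin{lemma}\label{lem: self-dual}
We have $b^+\leq3$. If $b^+=3$, there are harmonic self-dual forms $\eta_i$ with $\|\eta_i-\om_i\|_\infty\leq C\ep$.
\end{lemma}
\begin{proof}
Let $\eta=\sum_i\vp_i\om_i$ be harmonic, and put $\eta_0=\sum_i\bar\vp_i\om_i$. We have $|\nabla\vp_i|\leq C(|\nabla\eta|+\ep|\eta|)$. So Proposition \ref{prop: linear}--(3) and \eqref{eq: Sobolev} give $\|\eta-\eta_0\|_2\leq C\ep\|\eta\|_2$.

Since $|\nabla\eta_0|\leq C\ep\|\eta\|_2$, the identity \eqref{eq: Leibniz} shows that
\[
L(\eta-\eta_0)=-L\eta_0=\dv X+Y,\quad\text{with}\quad|X|+|Y|\leq C\ep\|\eta\|_2 .
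\]
Proposition \ref{prop: linear}--(2) now gives $\|\eta-\eta_0\|_\infty\leq C\ep\|\eta\|_2$. Thus the linear map $\eta\mapsto\eta_0$ is injective, with values in a $3$-dimensional space, and $\|\eta\|_2\leq2\|\eta_0\|_2$. If $b^+=3$, let $\eta_i$ be the preimage of $\om_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: gap}--(1)]
If $b_1=0$, then \eqref{eq: numerics} reads $4k=1+b^+$, and this lies between $1$ and $4$. So $k=1$, $b^+=3$ and $b^-=19$. The closed forms $\eta_i$ of Lemma \ref{lem: self-dual} are uniformly close to the $\om_i$, so they are hypersymplectic. Moreover $\eta_1$ tames $J_1$, so it is a symplectic form with $c_1=0$.

By Corollary \ref{cor: topology}, the finitely generated group $\pi_1(M)$ is virtually nilpotent, hence residually finite. If it were non-trivial, $M$ would have a connected finite cover of degree $d\geq2$. On this cover, \eqref{eq: numerics} gives $b^+\geq4d-1\geq7$, which contradicts Theorem \ref{thm: Bauer}. So $M$ is simply connected and spin, with the Betti numbers of K3. By Freedman's theorem it is homeomorphic to K3. Finally, Theorem \ref{thm: OAI} applies to $(\eta_1,\eta_2,\eta_3)$.
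\end{proof}

From now on we assume $b_1>0$. Then \eqref{eq: numerics} and Lemma \ref{lem: self-dual} give $4k\leq3$, so $k\leq0$. Consequently
\begin{equation}\label{eq: p1}
p_1(\Lm^2_-)[M]=3\sigma-2\chi=-96k\geq0 .
\end{equation}

\subsection{A connection with small curvature}\label{sec: Taubes}

Let $\mathfrak g=\mathfrak{so}(\Lm^2_-)$, and let $F\in\Omega^2(\mathfrak g)$ be the curvature of the Levi-Civita connection on $\Lm^2_-$. Its self-dual part $F^+$ is a natural linear image of $\Ric_0$. We remove most of $F^+$ by the method that Taubes introduced to construct instantons \cite{Tau82}. Adding a zeroth-order term to his equation avoids any obstruction.

\begin{proposition}\label{prop: Taubes}
There is a smooth $\beta\in\Omega^1(\mathfrak g)$ such that $[\beta]\leq C\ep$, and such that the curvature $\tilde F$ of $\nabla+\beta$ satisfies $\|\tilde F\|_2\leq C\ep$.
\end{proposition}
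\begin{proof}
Consider the operator $\mathcal L=2d_\nabla^+d_\nabla^*$ on sections of $\Lm^2_+\otimes\mathfrak g$. By the Weitzenb\"ock formula \cite{BL,Tau82}, $\mathcal L-\nabla^*\nabla$ is a natural linear image of $(\Scal,W^+,F^+)$. In particular, it does not involve $W^-$. By Lemma \ref{lem: div form}, $\mathcal L$ is $C\ep$-controlled, and $F^+=\dv X+Y$ with $|X|+|Y|\leq C\ep$.

We look for $\beta=d_\nabla^*u$, where $u$ solves
\begin{equation}\label{eq: Taubes}
(\mathcal L+1)u=-2F^+-2(d_\nabla^*u\w d_\nabla^*u)^+ .
\end{equation}
For smooth $u$, let $\Psi(u)$ be the result of applying $(\mathcal L+1)^{-1}$ to the right-hand side. Since $|d_\nabla^*u|\leq C|\nabla u|$, Proposition \ref{prop: linear}--(1) and Lemma \ref{lem: resolvent}--(2) give
\[
\nn{\Psi(u)}\leq C_1\ep+C_1\nn u^2,\qquad\nn{\Psi(u)-\Psi(u')}\leq C_1\big(\nn u+\nn{u'}\big)\nn{u-u'} .
\]
So the smooth sections $u_0=0$, $u_{j+1}=\Psi(u_j)$ satisfy $\nn{u_j}\leq2C_1\ep$, and they form a Cauchy sequence in this norm.

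We next show that the limit $u$ is smooth. In this paragraph, constants $C_M$ may depend on $(M,g)$. Elliptic estimates and the Gagliardo--Nirenberg inequality give
\[
\|u_{j+1}\|_{W^{2,5}}\leq C_M\big(1+\|\nabla u_j\|_{10}^2\big),\qquad\|\nabla v\|_{10}^2\leq C_M\|v\|_\infty\|v\|_{W^{2,5}} .
\]
Apply the second inequality to $v=u_j-u_l$, for $j\geq l$. If $l$ is fixed and large, then $\|v\|_\infty$ is as small as we wish, and we obtain
\[
\|u_{j+1}\|_{W^{2,5}}\leq C_{M,l}+\tfrac12\|u_j\|_{W^{2,5}} .
\]
Thus $(u_j)$ is bounded in $W^{2,5}$ and converges in $C^1$. The limit solves \eqref{eq: Taubes}, and it is smooth by Schauder theory.

We now have $[\beta]\leq C\nn u\leq C\ep$. By \eqref{eq: Taubes},
\[
\tilde F^+=F^++\tfrac12\mathcal Lu+(\beta\w\beta)^+=-\tfrac12u,
\]
so $\|\tilde F^+\|_\infty\leq C\ep$. By Chern--Weil theory, $\int(|\tilde F^+|^2-|\tilde F^-|^2)\vol$ is a positive multiple of $p_1(\Lm^2_-)[M]$. Hence \eqref{eq: p1} gives $\|\tilde F^-\|_2\leq\|\tilde F^+\|_2\leq C\ep$.
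\end{proof}

This gives us control of the Hodge Laplacian on all $2$-forms, including the anti-self-dual ones.

\begin{lemma}\label{lem: two-forms}
If the $2$-forms $\eta,\zeta$ satisfy $(L+1)\eta=\zeta$, then $\|\eta\|_8\leq C\|\zeta\|_2$.
\end{lemma}
\begin{proof}
The Riemann tensor is determined by the curvature of $\Lm^2_+$ and by $F=\tilde F-d_\nabla\beta-\beta\w\beta$. By \eqref{eq: natural} and Lemma \ref{lem: div form}, on $2$-forms we therefore have $L=\nabla^*\nabla+(\dv\cA)+\cB$, where now
\[
|\cA|\leq C(\ep+|\beta|)\quad\text{and}\quad|\cB|\leq C(\ep^2+|\beta|^2+|\tilde F|).
\]
Lemma \ref{lem: resolvent}--(3) and the inequality $\int|\tilde F|w^2\leq\|\tilde F\|_2\|w\|_4^2$ give, for every function $w$,
\begin{equation}\label{eq: form bound}
\int\big(|\cA|^2+|\cB|\big)w^2\leq C\ep\int\big(|\nabla w|^2+w^2\big).
\end{equation}
Take $w=|\eta|^2$ and put $\mathcal E=\int|\eta|^2(|\nabla\eta|^2+|\eta|^2)$, so that $\int(|\nabla w|^2+w^2)\leq4\mathcal E$. Test the equation against $|\eta|^2\eta$ and integrate by parts. By Cauchy--Schwarz and \eqref{eq: form bound},
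\[
\mathcal E\leq\int|\zeta||\eta|^3+C\int|\cA||\eta|^3|\nabla\eta|+\int|\cB||\eta|^4\leq\|\zeta\|_2\|\eta\|_6^3+C\sqrt\ep\,\mathcal E .
\]
Therefore $\|\eta\|_8^4=\|w\|_4^2\leq C\mathcal E\leq C\|\zeta\|_2\|\eta\|_8^3$.
\end{proof}

\subsection{An almost closed coframe}

The plan of building a coframe from the low spectrum and applying Ghanaat's theorem goes back to \cite{ACGR,AS}, where curvature bounds are assumed. Here Lemma \ref{lem: two-forms} takes the place of those bounds.

\begin{proposition}\label{prop: coframe}
There is a coframe $\theta_0,\dots,\theta_3$ on $M$ with
\[
\Big\|\sum_l\theta_l\otimes\theta_l-g\Big\|_\infty\leq C\ep\quad\text{and}\quad\|d\theta_l\|_8\leq C\ep .
\]
\end{proposition}
\begin{proof}
Choose a harmonic $1$-form $\alpha$ with $\|\alpha\|_2=1$. By Proposition \ref{prop: linear}--(3),
\begin{equation}\label{eq: alpha}
\nn\alpha\leq C\quad\text{and}\quad\|\nabla\alpha\|_2\leq C\ep .
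\end{equation}
Put $\alpha_0=\alpha$ and $\alpha_i=J_i\alpha$, for $i=1,2,3$. At each point these four forms are orthogonal and have the same length. Define
\[
\theta_l=(L+1)^{-1}\alpha_l,\quad\text{for}\quad l=0,\dots,3.
\]

\emph{Step 1: $\theta_l$ is close to $\alpha_l$.} Let $J$ be one of the $J_i$. Since $L\alpha=0$,
\[
L(J\alpha)=-\dv\big((\nabla J)\alpha\big)-(\nabla^kJ)\nabla_k\alpha+\Ric(J\alpha)-J\,\Ric(\alpha).
\]
Write $\Ric=\dv\cA+\cB$ as in Lemma \ref{lem: div form}, and apply the Leibniz rule to the last two terms. Since $|\nabla J|\leq C\ep$, we find
\[
L\alpha_l=\dv X+Y,\quad\text{with}\quad|X|\leq C\ep|\alpha|,\quad|Y|\leq C\ep\big(|\alpha|+|\nabla\alpha|\big).
\]
By \eqref{eq: alpha}, $\|X\|_8+\|\cG|Y|\|_\infty\leq C\ep$. As $(L+1)(\theta_l-\alpha_l)=-L\alpha_l$, Proposition \ref{prop: linear}--(1) yields
\begin{equation}\label{eq: theta alpha}
\nn{\theta_l-\alpha_l}\leq C\ep .
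\end{equation}

\emph{Step 2: $d\theta_l$ is small.} Since $d$ commutes with $L$, we have $(L+1)d\theta_l=d\alpha_l$. Also $\|d\alpha_l\|_2\leq C\ep$, by \eqref{eq: alpha}. So Lemma \ref{lem: two-forms} gives $\|d\theta_l\|_8\leq C\ep$. Combining this with \eqref{eq: theta alpha} and Lemma \ref{lem: resolvent}--(2), we obtain $[d\alpha_l]\leq C\ep$.

\emph{Step 3: $[\nabla\alpha]$ is small.} Regard $h=\nabla\alpha$ as a symmetric endomorphism. Up to sign and a term of size $C\ep|\alpha|$, the $2$-form $d\alpha_i$ equals $J_ih+hJ_i$. The linear map $h\mapsto(J_ih+hJ_i)_{i=1,2,3}$ is injective. Indeed, an endomorphism which anticommutes with $J_1$ and $J_2$ commutes with $J_3$, so it can anticommute with $J_3$ only if it vanishes. It follows that
\[
|\nabla\alpha|\leq C\sum_i|d\alpha_i|+C\ep|\alpha| .
\]
By Step 2, $[\nabla\alpha]\leq C\ep$.

\emph{Step 4: $|\alpha|$ is almost constant.} The function $v=|\alpha|^2$ has mean $1$, and Bochner's formula gives
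\[
v-1=\cG(v-1)-2\,\cG|\nabla\alpha|^2-2\,\cG\big(\Ric(\alpha,\alpha)\big).
\]
We bound the three terms using Lemma \ref{lem: resolvent}. The first is at most $C\|v-1\|_4\leq C\|\nabla v\|_2\leq C\ep$, by \eqref{eq: Sobolev} and \eqref{eq: alpha}. The second is at most $C\ep^2$, by Step 3. For the third, $\Ric(\alpha,\alpha)=\dv Z+W$ with $|Z|\leq C\ep$ and $|W|\leq C\ep(1+|\nabla\alpha|)$, so it is at most $C\ep$.

Hence $\|v-1\|_\infty\leq C\ep$. Together with \eqref{eq: theta alpha}, this shows that $|g(\theta_l,\theta_m)-\delta_{lm}|\leq C\ep$ everywhere.
\end{proof}

It remains to improve the $L^8$ bound on $d\theta$ to a pointwise bound.

\begin{proof}[Proof of Theorem \ref{thm: gap}--(2)]
Let $g'=\sum_l\theta_l\otimes\theta_l$. This metric is uniformly close to $g$, so it also satisfies \eqref{eq: Sobolev} with an absolute constant. From here on, all norms and operators refer to $g'$.

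The Levi-Civita connection form $\Gamma$ of $g'$ in the orthonormal coframe $\theta$ is a universal linear function of the components of $d\theta$. So $\|\Gamma\|_8\leq C\ep$. By Lemma \ref{lem: div form} with $E=T^*M$, the Hodge Laplacian $L'$ of $g'$ is $C\ep$-controlled on forms of every degree. Set $\theta_l'=(L'+1)^{-1}\theta_l$.

Since $|\nabla\theta_l|\leq C|\Gamma|$, the identity \eqref{eq: Leibniz} gives
\[
(L'+1)(\theta_l'-\theta_l)=-L'\theta_l=\dv X+Y,\quad\text{with}\quad|X|\leq C|\Gamma|,\quad|Y|\leq C|\Gamma|^2 .
\]
We also have $(L'+1)d\theta_l'=d\theta_l$. Apply Proposition \ref{prop: linear}--(1) and Lemma \ref{lem: resolvent}--(1) to both equations:
\[
\|\theta_l'-\theta_l\|_\infty\leq C\big(\|\Gamma\|_8+\|\Gamma\|_8^2\big)\leq C\ep,\qquad\|d\theta_l'\|_\infty\leq C\|d\theta_l\|_4\leq C\ep .
\]
Thus $\theta'$ is a coframe whose metric has diameter at most $2$, and $\sup|d\theta'|\leq C\ep$. By Theorem \ref{thm: Ghanaat}, $M$ is diffeomorphic to a nilmanifold.
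\end{proof}

\section{Discussion of results}

\subsection{Consequences for flows}

Let $\bom(t)$ be any family of $\SU(2)$-structures on a closed $4$-manifold, for example a solution of one of the flows in \cite{FS}. Unless $M$ is the K3 surface or a nilmanifold, Theorem \ref{thm: gap} gives
\[
\sup_M|T(t)|>\frac{\ep_0}{\diam(M,g(t))},\quad\text{for all }t .
\]
No choice of flow, and no choice of lower-order terms, can overcome this bound. It holds in particular on every exotic K3 surface, although these all admit $\SU(2)$-structures.

On any closed manifold, and for each group in Proposition \ref{prop: spinor}, a flow with bounded torsion and diameter has Gromov--Hausdorff subsequential limits at its final time, whether that time is finite or infinite. This follows from Corollary \ref{cor: topology}.

For a closed $\rG_2$-structure, the scalar curvature is a negative constant multiple of $|T|^2$ \cite[\S4.6]{Bry}. So for closed $\rG_2$-structures, Theorem \ref{thm: comparison} and Corollary \ref{cor: topology}--(1), (2), (3) hold under a lower bound on the \emph{scalar} curvature alone.

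\subsection{On the hypotheses}\label{sec: sharp}

\paragraph{Integral norms.} Let $N=(S^2\times S^2)\#(S^1\times S^3)$ and $M=T^4\#N$. This manifold is spin, with $\chi=\sigma=0$, so its positive spinor bundle has Euler number zero. Choose a metric on $M$ which is flat on the torus summand and on a collar of the connecting sphere. A constant unit spinor on that part extends to a unit spinor over the rest of $M$, because the Euler number is the only obstruction.

Now shrink the summand $N$ by a factor $\delta$, together with its metric and spinor. The resulting $\SU(2)$-structures have bounded diameter and volume bounded below, and
\[
\int_M|T|^q\,\vol=O(\delta^{4-q}).
\]
However, $\pi_1(M)=\mathbb Z^4*\mathbb Z$ is not virtually nilpotent. So Theorem \ref{thm: gap} fails for every $L^q$-norm with $q<4$. The case $q=2$ is the Dirichlet energy studied in \cite{FS}.

\paragraph{Volume.} The diameter cannot be replaced by $|M|^{1/4}$. An invariant $\SU(2)$-structure on $S^1\times S^3$ keeps the same value of $|T|$ when the circle is shortened, while the volume tends to zero.

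\paragraph{The structure group.} The restriction to Ricci-flat holonomy groups is essential. For $H=\mathrm U(2)$, every K\"ahler surface has $T=0$, and none of the conclusions of Corollary \ref{cor: topology} holds.

\subsection{Open questions}

We conclude with some questions that this article does not settle.
\begin{enumerate}
\item Do the Ricci-harmonic flow and the gradient flow of the Dirichlet energy exist for all time when $\tau(\bom(0))$ is small? On the K3 surface, do they converge?
\item In the first case of Theorem \ref{thm: gap}, is $\bom$ itself $C^0$-close to a hyperK\"ahler triple? A direct proof would remove the appeal to \cite{OAI}.
\item Does Theorem \ref{thm: gap} hold with $\|T\|_q$ in place of $\sup|T|$, for finite $q>4$?
\item Do non-collapsed limits of $\rG_2$- and $\Spin(7)$-structures with bounded torsion have singular sets of codimension at least four?
\end{enumerate}

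\end{document}
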